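\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\KU}{\mathsf{KU}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Bb}{\mathbb{B}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Af}{\mathfrak{A}}
\newcommand{\Bf}{\mathfrak{B}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\nn}{\mathsf{n}}
\newcommand{\Ed}{\mathsf{E}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tors}{Tors}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{rmk}[definition]{Remark}
\newtheorem{situation}[definition]{Situation}
\newtheorem{construction}[definition]{Construction}
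\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}

\begin{document}

\title{Complex $K$-theory of Gross--Siebert mirror pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gross and Siebert attach a mirror pair of Calabi--Yau orbifolds to Legendre dual simple tropical manifolds of dimension $n$. We prove that the two orbifolds have equivalent complex $K$-theory spectra, up to a shift by $n$ and a twist by a $2$-torsion class on the base. The twist vanishes if the base is a sphere or if $n\le 3$. The equivalence exchanges the polarisation with the monodromy, and sends the structure sheaf to the positive real section. We assume neither smoothness nor the existence of an ambient toric variety. The proof extends T-duality across the singular fibres, where characters of isotropy groups on one side are matched with connected components on the other.
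\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(B,\mathscr P,\varphi)$ be a closed, oriented, polarised tropical manifold of dimension $n$, which is positive and simple in the sense of Gross--Siebert \cite{GS1}. Let $(\check B,\check{\mathscr P},\check\varphi)$ be its discrete Legendre transform. By \cite{GS3,RS}, these are the intersection complexes of toric degenerations $\Xc\to\mathbb D$ and $\check\Xc\to\mathbb D$ with trivial gluing data. The general fibres $X$ and $\check X$ form a \emph{Gross--Siebert mirror pair}. They are Calabi--Yau varieties with abelian quotient singularities in codimension at least four, and we regard them as orbifolds. Everything we use about these objects is listed in Situations \ref{sit:trop} and \ref{sit:deg}.

The cotangent bundles of the maximal cells of $B$ glue to an oriented vector bundle $V$ of rank $n$ (Construction \ref{con:V}). We put $\alpha=W_3(V)\in H^3(B,\Zb)$. Bundles on a central fibre extend topologically to nearby fibres. This gives a meaning to $V$ and $\alpha$ on $X$, and to the polarisation $\Oc(1)$ on $\check X$.

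Our main result combines Theorems \ref{thm:a}, \ref{thm:b} and \ref{thm:c}.

\begin{theorem}\label{main}
Let $X$ and $\check X$ be a Gross--Siebert mirror pair of dimension $n$.
\begin{itemize}
\item[(a)] There is an equivalence of $\KU$-module spectra $\Psi\colon\KU(\check X)\simeq\Sigma^{-n}\KU(X,\alpha)$. In particular $\KU^*(\check X)\simeq\KU^{*-n}(X,\alpha)$, torsion included.
\item[(b)] On $K$-groups, $\Psi$ carries the tensor product with $\Oc(1)$ to the monodromy of $\Xc$ along a generator of $\pi_1(\mathbb D\setminus 0)$.
\item[(c)] The image of the structure sheaf under $\Psi$ is the class of the positive real section.
\end{itemize}
\end{theorem}

\begin{rmk}
Here $\KU$ denotes orbifold $K$-theory, which is locally equivariant $K$-theory. We define $\KU(X,\alpha)$ as $\Sigma^n\KU_c(X\times_BV^*)$, where $X\times_BV^*$ stands for the total space of $V^*$ over $X$. The class $\alpha$ is killed by $2$. It vanishes if $B$ is a sphere or if $n\le3$, and then $\KU(X,\alpha)\simeq\KU(X)$.
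\end{rmk}

For $n=3$ both varieties are smooth, and we obtain a statement about singular cohomology.

\begin{corollary}\label{cor:3}
If $n=3$, then $\KU^0(X)\simeq\KU^1(\check X)$ and $\KU^1(X)\simeq\KU^0(\check X)$. Moreover,
$$|\Tors H^2(X,\Zb)|\cdot|\Tors H^3(X,\Zb)|=|\Tors H^2(\check X,\Zb)|\cdot|\Tors H^3(\check X,\Zb)|.$$
\end{corollary}

If $X$ and $\check X$ are smooth, the rationalisation of (a) follows from the exchange of Hodge numbers proved in \cite{GS2}. Orbifolds cannot be avoided in dimension four and higher. Their twisted sectors are left aside in \emph{loc.\ cit.}; see \cite{Ru} for dimension four.

The prediction that mirror partners have the same integral $K$-theory comes from the theory of D-brane charges. Treumann \cite{Tr} states it as an equivalence of spectra, together with the compatibility (b). He proves the equivalence for a pair of flat threefolds, and identifies the singular fibres as the main obstacle in general. Batyrev--Kreuzer \cite{BK} had verified the prediction by computer for threefold hypersurfaces in toric varieties. Theorem \ref{main} establishes it in the framework of Gross and Siebert, which contains the Batyrev--Borisov construction \cite{G3}. The description of the monodromy as translation by a section, which underlies (b), goes back to Gross \cite{G1}. Dual topological torus fibrations on threefolds are constructed in \cite{G2}.

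Our starting point was the work of Groechenig--Shen \cite{GrS} on the same question for the $\mathrm{SL}_n$ and $\mathrm{PGL}_n$ Hitchin systems. There the torus fibrations are holomorphic, so that a Fourier--Mukai kernel can be extended over the singular fibres as a coherent complex. The base $B$ is only a real manifold, and we need a different mechanism.

We treat trivial gluing data, and hence all orbifolds deformation equivalent to $X$. Other connected components of the space of gluing data should correspond to gerbes on $\check X$, and are not considered. Nor do we claim that $\Psi$ is induced by an equivalence of categories.

\subsubsection*{Methods}

A torus can be degenerated in two linear ways. One can \emph{collapse} a subtorus, or one can \emph{cut} the torus down to the locus where some characters are close to $1$. These operations are Pontryagin dual. A singular fibre of $X$ is of neither kind. However, after multiplying by a vector space and discarding pieces with trivial $K$-theory, all fibres are obtained by cutting and collapsing. If the relevant lattices are not saturated, collapsing creates isotropy and cutting creates several components. Duality exchanges these two effects.

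We rely on the following work by other authors:
\begin{itemize}
\item the toric local models of Gross--Siebert \cite{GS2},
\item Connes' Thom isomorphism \cite{Co1} and his tangent groupoid \cite[II.5]{Co2},
\item sheaves of spectra on locally compact spaces \cite{HTT}.
\end{itemize}
Several ideas are borrowed as well. Crossed products are the standard tool for T-duality of torus \emph{bundles} \cite{RR,BEM,MR}, and the twist by $W_3$ is already present in that setting \cite{Ba}. Kato--Nakayama spaces were proposed as models of the general fibre in \cite{NO,Ar,RZ}. The union of products of dual cells appears in \cite{HZ}.

The new steps are:
\begin{itemize}
\item an explicit orbifold model of $X$ (Section \ref{sec:KN}),
\item its replacement by a family of cut and collapsed tori (Section \ref{sec:cut}),
\item T-duality for such families (Section \ref{sec:T}).
\end{itemize}

\section{Preliminaries}

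All spaces are locally compact, Hausdorff, second countable and of finite covering dimension. We write $\ee(x)=\exp(2\pi ix)$ and measure arguments in $\Rb/\Zb$. Principal values lie in $(-\frac12,\frac12]$.

\subsection{$K$-theory over a base}

\begin{lemma}\label{lem:sheaf}
Let $\Bf$ be a $C_0(Y)$-algebra. There is a hypercomplete sheaf of spectra on $Y$ whose sections over a compact set $C$ are $\KU(\Bf|_C)$, and whose compactly supported sections are $\KU(\Bf)$. In particular, a $C_0(Y)$-linear homomorphism which is a $\KU$-equivalence on every fibre is a $\KU$-equivalence.
\end{lemma}
\begin{proof}
Passing to the one-point compactification, we may assume $Y$ compact. The functor $C\mapsto\KU(\Bf|_C)$ satisfies Mayer--Vietoris for closed sets, and sends decreasing intersections to colimits. It is therefore a sheaf by \cite[Theorem 7.3.4.9]{HTT}. Hypercompleteness follows from $\dim Y<\infty$ by \cite[7.2.3.6 and 7.2.1.12]{HTT}.
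\end{proof}

\subsection{Orbispaces}\label{ssec:orb}

An \emph{orbispace} $\Zc$ is a separated topological stack which is locally the quotient of a space by a proper action of a finitely generated abelian group. A \emph{frame} is a finite family of Hermitian line bundles $\mathcal L_j$ on open substacks $U_j$, such that every character of every isotropy group occurs in some $\mathcal L_j$. All our orbispaces admit frames. We put
$$\Bf(\Zc)=\bigoplus_{j,j'}C_0\big(U_j\cap U_{j'},\,\mathcal L_j\otimes\mathcal L_{j'}^{-1}\big),$$
with matrix multiplication. This is the algebra of compact operators on a full Hilbert module over the $C^*$-algebra of an \'etale groupoid presenting $\Zc$. Hence $\KU_c(\Zc)=\KU(\Bf(\Zc))$ is compactly supported orbifold $K$-theory, and does not depend on the frame.

The entries of these matrices are functions of weight one on a space with a circle action. By Tietze's theorem and averaging, such functions extend from closed invariant subsets. We refer to this as the \emph{extension property}. It shows that the fibres of $\Bf(\Zc)$ over a base $Y$ are the algebras of the fibres of $\Zc$.

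A \emph{partial map} $\Zc\dashrightarrow\Zc'$ is a proper representable map defined on an open substack. Pullback and extension by zero give a map $\KU_c(\Zc')\to\KU_c(\Zc)$. If the partial map lies over a space $Y$, the property of being a $\KU$-equivalence can be checked on fibres, by Lemma \ref{lem:sheaf}. It can also be checked on the strata of a finite filtration of $Y$ by closed sets, by the five lemma.

\subsection{Pairs of pants}

We fix $\varepsilon=1/(2n)$.

\begin{definition}\label{def:aligned}
Let $z=[z_0:\dots:z_d]\in\mathbb P^d$ with $d\le n$. An index $j$ is \emph{dominant} if $|z_j|\ge\varepsilon\max_k|z_k|$. The point $z$ is \emph{aligned} if $|\arg(z_j/z_k)|<\frac18$ for all dominant $j,k$.
\end{definition}

Being aligned is an open condition. Since $\cos\frac\pi4>n\varepsilon$, an aligned point satisfies
\begin{equation}\label{eq:Re}
\operatorname{Re}\big((z_0+\dots+z_d)/z_j\big)>0\quad\text{for every dominant }j.
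\end{equation}
Let $W\subset\mathbb P^d$ be the open torus. Let $W^\circ\subset W$ be the locus $\sum z_j\neq0$, and $W'\subset W^\circ$ the aligned locus. The next lemma is a variant of the description of a pair of pants by its coamoeba (compare \cite{Sh}).

\begin{lemma}\label{lem:pants}
If $\Zc\to W$ is a locally trivial bundle of orbispaces, then $\KU_c(\Zc|_{W^\circ\setminus W'})=0$.
\end{lemma}
\begin{proof}
We show that $W'\subset W^\circ$ is a homotopy equivalence. Poincar\'e duality then gives $H^*_c(W^\circ\setminus W';\mathcal F)=0$ for every local system $\mathcal F$ on $W$. The lemma follows from the spectral sequence of the sheaf in Lemma \ref{lem:sheaf}.

Cover $W^\circ$ by the open sets $U_j=\{\operatorname{Re}(z_j/\sum z_k)>0\}$. Cover $W'$ by the open sets $U'_j$ on which $|z_j|>\varepsilon\max|z_k|$. By \eqref{eq:Re} we have $U'_j\subset U_j$. It suffices to compare the intersections $U'_J\subset U_J$ for each non-empty set of indices $J$.

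The arguments of $z_j/\sum z_k$ for $j\notin J$ define a map $U_J\to(S^1)^{J^c}$. In the chart $\sum z_k=1$ it is a submersion with non-empty convex fibres, so it is a homotopy equivalence.

On $U'_J$, scaling down the coordinates outside $J$ by a common factor creates no new dominant index. After making them non-dominant, we may contract the logarithms of the ratios $z_j/z_k$, for $j,k\in J$, linearly to zero. Thus $U'_J$ deformation retracts to the torus given by $z_j=1$ for $j\in J$ and $|z_j|=\varepsilon/2$ for $j\notin J$. This torus maps to $(S^1)^{J^c}$ by a homotopy equivalence.
\end{proof}

\section{The Kato--Nakayama model}\label{sec:KN}

\subsection{Tropical data}

We recall what positivity and simplicity provide. See \cite[Section 1.5]{GS1} and the notational summary of \cite{GS2}.

\begin{situation}\label{sit:trop}
We write $v$ for vertices, $\sigma$ for maximal cells and $\rho$ for cells of codimension one. As in \cite{GS2,GS3}, cells do not self-intersect. The cotangent lattices at $v$ and on $\sigma$ are $N_v$ and $N_\sigma$. For $v\in\sigma$ there is a parallel transport $p_{\sigma v}\colon N_v\to N_\sigma$. The tangent lattice $\Lambda_\tau$ of a cell $\tau$ and its annihilator $\Lambda_\tau^\perp$ are identified consistently by all $p_{\sigma v}$ with $v\in\tau\subset\sigma$.

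The dual cell $\check\tau$ is a lattice polytope with tangent lattice $\Lambda_\tau^\perp$ and vertices $\check\sigma$, for $\sigma\supset\tau$. If $\sigma$ and $\sigma'$ meet along $\rho$, then $\check\sigma'-\check\sigma=\kappa_\rho d$. Here $\kappa_\rho>0$ is the kink of $\varphi$, and $d\in\Lambda_\rho^\perp$ is the primitive vector which is positive on $\sigma$.

Each cell $\tau$ has a finite set $I(\tau)$ of \emph{factors}. A factor $i$ consists of a set $E_i$ of edges of $\tau$, a set $R_i$ of cells $\rho\supset\tau$, and lattice simplices $\Delta_i\subset\Lambda_\tau\otimes\Rb$ and $\check\Delta_i\subset\Lambda_\tau^\perp\otimes\Rb$ of positive dimension, given up to translation. The following properties hold.
\begin{itemize}
\item[(S1)] The sets $E_i$ are disjoint. The normal fan of $\tau$ refines that of $\Delta_i$, so that $v\in\tau$ selects a vertex $m_{iv}$ of $\Delta_i$. For an edge from $v$ to $v'$, the vector $m_{iv'}-m_{iv}$ is its primitive direction if the edge belongs to $E_i$, and is zero otherwise. The same holds for $R_i$, $\check\tau$ and $\check\Delta_i$, where $\sigma$ selects a vertex $l_{i\sigma}$.
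\item[(S2)] Let $L_i\subset\Lambda_\tau^\perp$ and $\check L_i\subset\Lambda_\tau$ be generated by the edges of $\check\Delta_i$ and $\Delta_i$ respectively. The sums $\bigoplus_iL_i$ and $\bigoplus_i\check L_i$ are direct. They need not be saturated.
\item[(S3)] For $v,v'\in\tau\subset\sigma,\sigma'$ we have
$$p_{\sigma'v'}p_{\sigma v'}^{-1}-p_{\sigma'v}p_{\sigma v}^{-1}=-\sum_{i\in I(\tau)}(l_{i\sigma'}-l_{i\sigma})\otimes(m_{iv'}-m_{iv}).$$
\item[(S4)] Let $\omega\subset\tau$. The factors of $\tau$ for which $E_i$ contains an edge of $\omega$ correspond bijectively to the factors of $\omega$ for which $R_i$ contains some $\rho\supset\tau$. Under this bijection, $\Delta_i(\omega)$ is the face of $\Delta_i(\tau)$ selected by $\omega$, and $\check\Delta_i(\tau)$ is the face of $\check\Delta_i(\omega)$ selected by $\check\tau$.
\end{itemize}
The Legendre transform exchanges $v$ with $\sigma$, $m$ with $l$, and $p_{\sigma v}$ with its transpose. It preserves these properties. Every construction below therefore has a mirror, which we mark by a check.
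\end{situation}

Let $P_\tau$ be the projective toric variety of $\tau$, with open orbit $O_\tau$. We identify $\tau$ with the non-negative part of $P_\tau$ by the moment map. For $b\in B$, let $\tau(b)$ be the smallest cell containing $b$.

For $i\in I(\tau)$, the vertices $m$ of $\Delta_i$ have weights $\varpi_m=|z^m|/\sum_{m'}|z^{m'}|$, which are continuous on $\tau$. Definition \ref{def:aligned} tells us which vertices are dominant at $b\in\tau$. Let $C_i(b)$ be the real span of their differences. Let $\bar m_i(b)$ be the average of the vertices with weights proportional to $\max(0,\varpi_m-\varepsilon\max_{m'}\varpi_{m'})$. It is continuous in $b$, and is a convex combination of dominant vertices.

Let $B_v$ be the set of points, in cells containing $v$, at which $|z^m|\le1$ for all $m$ in the tangent cone at $v$. The $B_v$ form a closed cover of $B$. For $b\in B_v$ we have $v\in\tau(b)$, and each $m_{iv}$ is dominant at $b$.

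The mirrors of $C_i(b)$, $\bar m_i(b)$ and $B_v$ are denoted by $A_i(\check b)$, $\bar l_i(\check b)$ and $\check B_\sigma$.

\subsection{The model}

\begin{construction}\label{con:V}
We glue the bundles $\sigma\times(N_\sigma\otimes\Rb)$ by the maps
\begin{equation}\label{eq:q}
q_{\sigma'\sigma}(b)=p_{\sigma'v}p_{\sigma v}^{-1}+\sum_{i\in I(\tau(b))}(l_{i\sigma'}-l_{i\sigma})\otimes(m_{iv}-\bar m_i(b)),\qquad v\in\tau(b).
\end{equation}
They are independent of $v$ by (S3) and continuous by (S4). They form a cocycle, because the differences of the $l$'s annihilate those of the $m$'s. We obtain an oriented vector bundle $V$ on $B$, with a lattice $N_\sigma\subset V|_\sigma$ for each $\sigma$. The inclusions $\Lambda_{\tau(b)}^\perp\subset V_b$ and $\Lambda_{\tau(b)}\subset V_b^*$ do not depend on $\sigma$.
\end{construction}

Let $L_b$ be the sum of the $L_i$ over those $i\in I(\tau(b))$ with $C_i(b)\ne0$. Put $\Pi_b=N_\sigma/L_b$. By (S3), the maps $p_{\sigma v}$ with $b\in B_v\cap\sigma$ identify all the groups $N_\sigma/L_b$ and $N_v/L_b$ consistently.

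If $b'$ is close to $b$, then $L_{b'}$ is a direct summand of $L_b$, by (S2) and (S4). So a character of $\Pi_b$ induces a character of $\Pi_{b'}$, and $\Tors\Pi_{b'}$ injects into $\Tors\Pi_b$.

For $\theta\in V_b$ and $i\in I(\tau(b))$ put
$$f_i(\theta)=\sum_m\varpi_m(b)\,\ee\big(\la m-\bar m_i(b),\theta\ra\big).$$
A \emph{phase} of $f_i$ is a real number $h_i$ with $f_i=|f_i|\,\ee(h_i)$. If $C_i(b)=0$, then $\operatorname{Re}f_i>0$, and in that case we require $h_i$ to be the principal value.

\begin{construction}\label{con:X}
Let $\lambda\in\Rb$. Over a small neighbourhood of $b_0\in B$, we form the quotient of $\bigsqcup_\sigma V|_\sigma$ in which $(\sigma,\theta)$ and $(\sigma',\theta')$ are identified whenever
\begin{equation}\label{eq:glue}
\theta'\equiv\theta-\lambda(\check\sigma'-\check\sigma)-\sum_ih_i(\theta)(l_{i\sigma'}-l_{i\sigma})\quad\text{modulo}\quad L_{b_0}+\sum_{f_i(\theta)=0}L_i\otimes\Rb .
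\end{equation}
The choice of phases is immaterial, and the relation preserves the $f_i$. It is a closed equivalence relation by (S4).

Translation by $N_\sigma$ in the chart $\sigma$ defines a proper action of $\Pi_{b_0}$. Indeed, for $\nu\in N_\sigma$ and $b\in B_v$ we may take $h_i(\theta+\nu)=h_i(\theta)+\la m_{iv}-\bar m_i,\nu\ra$, and then \eqref{eq:q} shows that $\theta'$ changes by $p_{\sigma'v}p_{\sigma v}^{-1}\nu$. The stabiliser of $\theta$ is the torsion subgroup of $N_\sigma/\bigoplus_{f_i(\theta)=0}L_i$.

For $b$ near $b_0$, the presentation at $b_0$ is the quotient of the presentation at $b$ by the free action of $L_{b_0}/L_b$. The quotient stacks therefore glue to a compact orbispace $X^\lambda\to B$.
\end{construction}

A character $\chi$ of $\Pi_{b_0}$ defines a line bundle, whose sections are the functions of \emph{weight} $\chi$, that is, $\phi(\theta+\nu)=\chi(\nu)\phi(\theta)$. We fix finitely many characters $\chi_j$ of groups $\Pi_{b_j}$, defined on small neighbourhoods $U_j$ of $b_j$, which restrict to all characters of $\Tors\Pi_b$ at every $b$. We add the trivial character on all of $B$. This frame will be used for all models of $X$.

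\subsection{Comparison with the degeneration}

\begin{situation}\label{sit:deg}
Let $t\colon\Xc\to\mathbb D$ be a proper flat map from a normal complex space to a small disc, with the following properties.
\begin{itemize}
\item[(G1)] The central fibre $\Xc_0$ is the reduced union of the $P_\sigma$, glued along the $P_\tau$ by the identity maps.
\item[(G2)] Let $\sigma,\sigma'$ meet along $\rho$, let $v\in\rho$, and let $\zeta\in N_v^*$ satisfy $\la\zeta,d\ra=1$. Near a general point of $P_\rho$ there are functions $u,u'$ with $(u,u')=(z^\zeta,0)$ on $P_\sigma$ and $(u,u')=(0,z^{-\zeta})$ on $P_{\sigma'}$, such that $uu'=t^{\kappa_\rho}F$. The restriction of $F$ to $P_\rho$ is $\sum_mz^{m-m_{iv}}$ if $I(\rho)=\{i\}$, and is $1$ if $I(\rho)=\emptyset$.
\item[(G3)] Let $z\in O_\omega$, and let $I\subset I(\omega)$ be the set of factors for which $\sum_mz^m=0$. Consider the cone generated by $\check\omega\times\{\delta_0\}$ and the $\check\Delta_i\times\{\delta_i\}$, $i\in I$, with respect to the lattice $\Lambda_\omega^\perp\oplus\Zb\delta_0\oplus\bigoplus_{i\in I}\Zb\delta_i$. The germ of $\Xc$ at $z$ is the product of a smooth germ and the germ of the toric variety of this cone at its fixed point. The function $t$ is the monomial $\delta_0^*$, and $P_\sigma$ is the divisor of the ray through $(\check\sigma,\delta_0)$.
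\end{itemize}
We let $X$ be a fibre over a small $t\neq0$, with its canonical orbifold structure.
\end{situation}

The formal degeneration of \cite{GS3} with trivial gluing data satisfies (G1) and (G2) by construction. It is the completion of an analytic family by \cite{RS}. Property (G3) is the content of \cite[Section 2]{GS2}; one passes from formal to analytic germs by Artin approximation. See also \cite[Section 4]{Ar}.

Let $\Xc^{\log}$ be the Kato--Nakayama space of the log structure formed by the functions which are invertible away from $\Xc_0$. Let $\Xc_{0,\lambda}^{\log}$ be its part over $t=0$ with $\arg t=\lambda$.

\begin{lemma}\label{lem:local}
The orbifold structure on $\Xc\setminus\Xc_0$ extends canonically to $\Xc^{\log}$. Near each of its points, $\Xc^{\log}_{0,\lambda}$ has a collar in the orbispace $\{\arg t=\lambda\}$.
\end{lemma}
\begin{proof}
We work in the model (G3). Let $K$ be the dual cone, identified with the non-negative part of the toric variety, and let $\mathbb T$ be the compact torus. Call the rays $(l,\delta_i)$ with $i\in I$ \emph{horizontal}.

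The Cartier divisors supported on $\Xc_0$ near a point are given by the monomials of order zero along the horizontal divisors through that point. Up to the smooth factor, $\Xc^{\log}$ is therefore obtained from $K\times\mathbb T$ as follows: over each point of $K$, collapse the subtorus spanned by the horizontal rays which vanish there.

The horizontal rays are primitive, and independent by (S2). We replace $\mathbb T$ by a finite cover in whose lattice they are part of a basis. This gives a chart with group $\Gamma_z=\Tors(\Lambda_\omega^\perp/\bigoplus_{i\in I}L_i)$, which is the usual smooth chart for $t\ne0$. Translation of $K$ by multiples of $\delta_0^*$ does not change the pairings with horizontal rays. It provides an equivariant collar.

Take a conical neighbourhood of a point above $z$ in this chart, or in its part over $t=0$. By the collar, its free locus is dense, and is homotopy equivalent to the complement of subspaces of codimension at least two in a complex vector space. So the free locus is connected and simply connected. The chart is thus the completion, in the sense of Fox \cite{Fox}, of the universal cover of the regular part of a small neighbourhood. This description is intrinsic, so the charts are compatible.
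\end{proof}

\begin{proposition}\label{prop:KN}
There is an isomorphism of orbispaces $X^\lambda\simeq\Xc^{\log}_{0,\lambda}$, depending continuously on $\lambda$.
\end{proposition}
\begin{proof}
We begin with the coarse spaces. Take a function which is invertible away from $\Xc_0$, divide it by a suitable power of $t$, and restrict it to $P_\sigma$. The result is a monomial times a unit. Taking arguments defines a continuous map
$$j_\sigma\colon V|_\sigma/N_\sigma\to\Xc^{\log}_{0,\lambda}$$
over $P_\sigma$.

Let $z\in O_\omega$. By (G3), the Cartier divisors supported on $\Xc_0$ near $z$, modulo $t$, form the annihilator of $\bigoplus_{i\in I}L_i$ in the dual of $\Lambda_\omega^\perp$. Hence $j_\sigma$ is surjective over $z$, and its fibres are the orbits of $\sum_{i\in I}L_i\otimes\Rb$. This is \eqref{eq:glue} for $\sigma'=\sigma$.

Let $\sigma,\sigma'$ meet along $\rho$. At a general point of $P_\rho$, the group of the log structure is generated by units, $t$ and $u$. By (G2), we have $j_\sigma(\theta)=j_{\sigma'}(\theta')$ precisely when
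$$p_{\sigma'v}^{-1}\theta'\equiv p_{\sigma v}^{-1}\theta-(\arg F+\kappa_\rho\lambda)\,d\pmod{N_v}.$$
Since $\arg F=h_i-\la m_{iv}-\bar m_i,\theta\ra$, formula \eqref{eq:q} turns this into \eqref{eq:glue}. By continuity, the identification persists over all of $\rho$ for some choice of phase. The previous paragraph shows that the choice does not matter.

Any two maximal cells containing $\omega$ are joined by a chain of adjacent ones. So the $j_\sigma$ induce a continuous bijection between compact coarse spaces.

At a point $x$ above $z$, both isotropy groups are $\Gamma_z$. The chart of Construction \ref{con:X} is a covering over the regular locus. Its local monodromy maps the local fundamental group at $x$, which has order $|\Gamma_z|$, to the stabiliser of $x$.

This map is surjective. Indeed, let $\nu\in N_\sigma\cap\sum_{i\in I}L_i\otimes\Rb$. The loop $\theta+[0,1]\nu$ over a nearby interior point of $\sigma$ lies in the regular locus, is close to $x$, and has monodromy $\nu$. The map is therefore bijective at every point, and the two charts are Fox completions of the same covering.
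\end{proof}

\begin{proposition}\label{prop:nearby}
There is an equivalence $\KU(X)\simeq\KU(X^0)$. It identifies the monodromy of $\Xc$ with transport along the family $X^\lambda$, $0\le\lambda\le1$. The same holds with the twist $\alpha$.
\end{proposition}
\begin{proof}
Let $\Zc_\lambda\subset\Xc^{\log}$ be the locus $\arg t=\lambda$, $|t|\le r$, for small $r$. By (G3) and Ehresmann's theorem, the family of orbifolds is locally trivial over $t\ne0$. So the complement of $X^\lambda$ in $\Zc_\lambda$ is $X\times(0,r]$, which has trivial $\KU_c$. Hence $\KU(\Zc_\lambda)\simeq\KU(X^\lambda)$.

Let $\iota$ be the inclusion of this complement. Let $\mathcal F$ be the sheaf of Lemma \ref{lem:sheaf} on the coarse space of $\Zc_\lambda$. By the local collars and homotopy invariance, $\mathcal F\to\iota_*\iota^*\mathcal F$ is an equivalence on stalks. Taking global sections gives $\KU(\Zc_\lambda)\simeq\KU(X)$.

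Both equivalences are restriction maps. By Lemma \ref{lem:sheaf} they hold in the family over $\lambda\in[0,1]$, which proves the statement on monodromy. The argument is unchanged on the total space of $V^*$.
\end{proof}

\section{Cutting and collapsing}\label{sec:cut}

\subsection{A common base}

Put $\Bb=\bigcup_\tau\tau\times\check\tau\subset B\times\check B$. A point $(b,\check b)\in\Bb$ determines cells $\omega\subset\eta$, such that $b$ is interior to $\omega$ and $\check b$ is interior to $\check\eta$.

A factor is \emph{active} at $(b,\check b)$ if $C_i(b)\neq0$ and $A_i(\check b)\ne0$. By (S4), the active factors and their data can be computed in any cell between $\omega$ and $\eta$. For $v\in\omega$ and $\sigma\supset\eta$, the same is true of
$$\nn_{\sigma v}=\sum_i\big(l_{i\sigma}-\bar l_i(\check b)\big)\otimes\big(m_{iv}-\bar m_i(b)\big).$$
Any product of two such operators is zero.

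\begin{lemma}\label{lem:dual}
The pullbacks of $V$ and $\check V$ to $\Bb$ are dual. Inside $V$, the parallel transport $N_v\to N_\sigma$ is the map $p_{\sigma v}=1-\nn_{\sigma v}$.
\end{lemma}
\begin{proof}
The dual of $\check V$ is glued from the spaces $N_v\otimes\Rb$. Put $q_{\sigma v}=p_{\sigma v}(1+\nn_{\sigma v})$. By \eqref{eq:q} we have $q_{\sigma'v}=q_{\sigma'\sigma}q_{\sigma v}$. The transposes satisfy the mirror identity. So the $q_{\sigma v}$ define an isomorphism $\check V^*\simeq V$, under which $p_{\sigma v}=(1+\nn_{\sigma v})^{-1}$.
\end{proof}

\begin{construction}
We define an orbispace $X^\sharp\to\Bb$ as in Construction \ref{con:X} with $\lambda=0$, making two changes. The chart $\sigma$ is used only where $\check b\in\check B_\sigma$. In \eqref{eq:glue}, the space $L_i\otimes\Rb$ is replaced by $A_i(\check b)$. The choice of phases remains immaterial, since $l_{i\sigma'}-l_{i\sigma}\in A_i(\check b)$ on overlaps. The formula
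$$(\sigma,\theta)\mapsto\big(\sigma,\theta+\lambda(\check b-\check\sigma)\big)$$
defines a continuous family of proper representable maps $\pi_\lambda\colon X^\sharp\to X^\lambda$.
\end{construction}

\begin{proposition}\label{prop:sharp}
The map $\pi_\lambda$ is a $\KU$-equivalence, also on the total spaces of $V^*$.
\end{proposition}
\begin{proof}
We check this over a point of $X^\lambda$ lying above the interior of $\omega$. Let $I$ be the set of factors with $f_i=0$, and $\Gamma$ the isotropy group. Put $T_i=(L_i\otimes\Rb)/L_i$. The fibre is $[Z/\Gamma]$, where $Z$ is obtained from $\check\omega\times\prod_{i\in I}T_i$ by collapsing the directions $A_i(\check b)$.

The space $Z$ is pulled back along the map $g\colon\check\omega\to\prod_{i\in I}\check\Delta_i$ given by the weights. In logarithmic coordinates, $g$ restricts to a linear surjection between the interiors, by (S2). For the inclusion $\iota$ of the interior of a polytope we have $R\iota_*\Zb=\Zb$. It follows that $Rg_*\Zb=\Zb$, so the fibres of $g$ are acyclic. By Lemma \ref{lem:sheaf} we may replace $\check\omega$ by $\prod\check\Delta_i$.

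Along the straight-line contraction to the barycentre, the sets of dominant vertices only grow. At the barycentre every vertex is dominant. This contracts our space equivariantly to a point.
\end{proof}

\subsection{The cut model}

Let $\Ed$ be the set of edges of $B$, and put $Y=\Bb\times\Rb^\Ed$. For each edge $e$, choose a continuous function $\psi_e\ge0$ on $B$ which is positive exactly on the open star of $e$. For a factor $i$ which is active at $y=(b,\check b,x)$, put
$$g_i(y)=\sum_{e\in E_i}\psi_e(b)\,x_e .$$
By (S1) and (S4), the $g_i$ are well-defined, linearly independent forms in $x$. An active factor is \emph{collapsed} at $y$ if $g_i\le0$, and \emph{cut} if $g_i\ge0$. Let
$$A_y=\bigoplus_{i\text{ collapsed}}A_i(\check b)\subset V_y,\qquad C_y=\bigoplus_{i\text{ cut}}C_i(b)\subset V_y^* .$$
These spaces annihilate each other, and can only shrink at nearby points.

We use two kinds of closed charts $Y_\gamma\subset Y$, namely $Y_\sigma=\{\check b\in\check B_\sigma\}$ and $Y_v=\{b\in B_v\}$. On $Y_v\cap Y_\sigma$, the operator $\nn_{\sigma v}$ lies in the sum of the spaces $A_i\otimes C_i$ over the active factors. Since every active factor is cut or collapsed, we have
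\begin{equation}\label{eq:n}
\nn_{\sigma v}(C_y^\perp)\subset A_y,\qquad\nn_{\sigma v}(A_y)=0,\qquad\nn_{\sigma v}(V_y)\subset C_y^\perp .
\end{equation}

A factor $i$ is \emph{aligned} at $\theta\in V_y$ if $\la m-m',\theta\ra$ is at distance less than $\frac18$ from an integer for all dominant $m,m'$. The nearest integers then define a linear form $\mu_i(\theta)$ on $C_i(b)$.

Let $\Theta\subset V$ be the open set where all cut factors are aligned. On it, the $\mu_i$ combine to $\mu(\theta)\in C_y^*=V_y/C_y^\perp$. The values of $\mu$ index the connected components of $\Theta_y$. Let $\Omega\subset\Theta$ be the open subset $\mu=0$.

\begin{construction}\label{con:T}
Over a small neighbourhood of $b_0\in B$, we form the quotient of $\bigsqcup_\gamma\Theta|_{Y_\gamma}$ by the translations in $A_y+L_{b_0}$ and by the identifications
\begin{equation}\label{eq:trans}
(v,\theta)\sim\big(\sigma,\theta-\nn_{\sigma v}\mu(\theta)\big).
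\end{equation}
The right-hand side is defined modulo $A_y$, by \eqref{eq:n}. By Lemma \ref{lem:dual}, the translations by $N_\gamma$ induce an action of $\Pi_{b_0}$. The quotient stacks glue to an orbispace $\Tc\to Y$, the \emph{cut model}.

The mirror $\check\Tc\to Y$ is defined in the same way, using $V^*$ and the forms $-g_i$. Thus $A_y$ and $C_y$ exchange their roles.
\end{construction}

The next lemma shows that this gluing is consistent. Let $S_y\subset V_y$ be the group of vectors which are integral on $\check L_{\check b}$. Its mirror $\check S_y\subset V_y^*$ consists of the covectors which are integral on $L_b$.

\begin{lemma}\label{lem:coords}
We have $\Theta_y=\Omega_y+S_y$. For $w\in\Omega_y$ and $s\in S_y$, the identification \eqref{eq:trans} reads $(v,w+s)\sim(\sigma,w+p_{\sigma v}s)$. The transition maps are homeomorphisms, and satisfy the cocycle condition.
\end{lemma}
\begin{proof}
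The differences of dominant vertices of cut factors generate a direct summand of $\check L_{\check b}$. So $\mu(\theta)$ is the restriction of some $s\in S_y$, and then $\theta-s\in\Omega_y$. The formula follows from Lemma \ref{lem:dual}.

Near a given point we may keep $s$ constant in $N_v\otimes\Rb$, which proves continuity. By (S3), transport around a closed chain of charts is $1+\sum l\otimes m$, where $l\in L_i$ and $m\in\check L_i$ belong to active factors. It changes $s$ by an element of $L_b$.
\end{proof}

\subsection{Comparison with the cut model}

Let $i$ be aligned at $\theta$. For a dominant vertex $m$, let $a_m$ be the principal argument of $f_i(\theta)\,\ee(-\la m-\bar m_i,\theta\ra)$. By \eqref{eq:Re} we have $|a_m|<\frac14$. The number
$$k_i(\theta)=a_m+\la m-\bar m_i,\theta-\mu_i(\theta)\ra$$
does not depend on $m$, since two choices differ by an integer of absolute value less than one. Averaging over $m$ with the weights defining $\bar m_i$ shows that $k_i$ is a weighted mean of the $a_m$. So $k_i$ is continuous, bounded and $N_\sigma$-periodic. For $b\in B_v$, a phase of $f_i$ is
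\begin{equation}\label{eq:phase}
h_i=k_i+\la m_{iv}-\bar m_i,\mu_i\ra .
\end{equation}

\begin{lemma}\label{lem:c}
The following formula defines a partial map $c\colon X^\sharp\times\Rb^\Ed\dashrightarrow\Tc$ over $Y$, with domain $\{\theta\in\Theta\}$:
$$c(\sigma,\theta)=\Big(\sigma,\ \theta+\sum_{i\text{ aligned}}k_i(\theta)\,(l_{i\sigma}-\bar l_i)\Big).$$
\end{lemma}
\begin{proof}
Let $\theta\in\Theta_y$, and suppose that $i$ is not aligned. Then either $A_i=0$, or $i$ is active and not cut. In both cases $A_i\subset A_y$. Hence $c$ respects the collapses in $X^\sharp$. Since the $k_i$ are bounded, this also shows that $c$ is continuous where a factor ceases to be aligned.

Let $(\sigma,\theta)\sim(\sigma',\theta')$, and use the phases \eqref{eq:phase} for the aligned factors. Modulo $A_y+L_{b_0}$, the vector components of the two images differ by
$$-\sum_{i\text{ aligned}}\la m_{iv}-\bar m_i,\mu_i\ra(l_{i\sigma'}-l_{i\sigma})\equiv-(\nn_{\sigma'v}-\nn_{\sigma v})\mu .$$
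They are therefore identified by \eqref{eq:trans}.

The map is $\Pi_{b_0}$-equivariant, hence representable. It preserves the numbers $\la m-m',\theta\ra$, which define $\Theta$ inside a bundle of compact tori. So it is proper.
\end{proof}

\begin{proposition}\label{prop:cut}
The partial map $c$ is a $\KU$-equivalence, also on the total spaces of $V^*$.
\end{proposition}
\begin{proof}
It suffices to work over a fixed point $\check b$, and then over the interior of a fixed cell $\omega$. There $V$ is trivial, and a single chart $\sigma$ suffices. Scaling the $k_i$ to zero is a homotopy of partial maps, so we may assume that $c$ is induced by the identity of $V$.

Over our stratum, $V/N_\sigma$ is a trivial torus bundle over $O_\omega$. The orbispace $X^\sharp$ is obtained from it by collapsing $A_i$ where $f_i=0$. Let $X^\flat$ be obtained by collapsing $A_i$ on the larger set where $i$ is not aligned. Then $c$ factors as
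$$X^\sharp\times\Rb^\Ed\to X^\flat\times\Rb^\Ed\dashrightarrow\Tc .$$

For the first map, put $W_i=\Hom(\check L_i,\Cb^*)$. By (S2), $O_\omega$ is a finite cover of the product of the $W_i$ and a further torus. We enlarge the collapsed locus for one factor $i$ at a time. This changes nothing except over $W_i^\circ\setminus W_i'$. There, source and target are restrictions of locally trivial bundles over $W_i$. Both have trivial $\KU_c$ by Lemma \ref{lem:pants}.

For the second map we also fix $b$. We use the $g_i$ as coordinates on $\Rb^\Ed$, and again treat one active factor at a time. First we remove the locus where $i$ is not aligned and $g_i\ge0$. Then we collapse $A_i$ on the locus where $i$ is aligned and $g_i\le0$. Each piece which is removed, replaced or created is a product with a closed half-line. It therefore has trivial $\KU_c$.
\end{proof}

The proof uses only continuity and linear independence of the $g_i$. It therefore applies to $\check\Tc$ as well.

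\section{T-duality for the cut models}\label{sec:T}

The goal of this section is the following result.

\begin{theorem}\label{thm:T}
There is an equivalence $\KU_c(\check\Tc)\simeq\KU_c(\Tc\times_YV^*)$.
\end{theorem}

We use the frame $(U_j,\chi_j)$ on $\Tc$ and its mirror $(\check U_k,\check\chi_k)$ on $\check\Tc$. We give $V$ and $V^*$ the measures for which $N_\gamma$ and $N_\gamma^*$ have covolume one. These do not depend on $\gamma$.

\subsection{The fibres}\label{ssec:fibres}

Fix $y\in Y_\gamma$. Choose a splitting $N_\gamma=N_1\oplus N_2\oplus N_3$, with $N_1=N_\gamma\cap A_y$ and $N_1\oplus N_2=N_\gamma\cap C_y^\perp$. Let $V_1,V_2,V_3$ be the real spans, and let $T$ and $\check T$ be the dual tori $V_2/N_2$ and $V_2^*/N_2^*$. Then
$$\Omega_y=V_1\times V_2\times Z,\qquad\check\Omega_y=\check Z\times V_2^*\times V_3^*,$$
with bounded convex open sets $Z\subset V_3$ and $\check Z\subset V_1^*$.

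Consider the finite groups $\Gamma=N_1/(N_1\cap L_b)$ and $\check\Gamma=N_3^*/(N_3^*\cap\check L_{\check b})$. The components of $\Tc_y$ are indexed by $\mu$ modulo $N_3$, that is, by the characters $\ee(\mu)$ of $\check\Gamma$. Each component is isomorphic to $B\Gamma\times T\times Z$. In the same way, the components of $\check\Tc_y$ are indexed by the characters $\ee(\check\mu)$ of $\Gamma$, and each is isomorphic to $\check Z\times\check T\times B\check\Gamma$.

A matrix entry of weight $\chi_j/\chi_{j'}$ vanishes on $\Tc_y$ unless $\chi_j$ and $\chi_{j'}$ agree on $\Gamma$. So $\Bf(\Tc_y)$ and $\Bf(\check\Tc_y)$ both split into \emph{blocks}, indexed by pairs of characters of $\Gamma$ and $\check\Gamma$. By the choice of frames, no block is zero.

\subsection{The deformation}

\begin{construction}
A \emph{kernel} of weight $\chi$ is a family of continuous functions $k_\gamma(r,\theta,u)$. They are defined for $r\in[0,1]$, $\theta\in\Theta_y$ and $u\in V_y$ such that $\theta+ru$ lies in the same component of $\Theta_y$ as $\theta$. In the variable $\theta$ they transform like a function of weight $\chi$ on $\Tc$. Their support is compact modulo these transformations.

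We consider matrices $(k_{jj'})$ of kernels of weight $\chi_j/\chi_{j'}$, supported over $U_j\cap U_{j'}$, with
$$(kk')(r,\theta,u)=\int_{V_y}k(r,\theta,u')\,k'(r,\theta+ru',u-u')\,du',\qquad k^*(r,\theta,u)=\overline{k(r,\theta+ru,-u)}^{\,T}.$$
These operations do not depend on the chart, since \eqref{eq:trans} is a translation on each component of $\Theta_y$.

Over $Y_\gamma$, extension by zero embeds this algebra in the crossed product by $V$ of the corresponding algebra of matrices on $[0,1]\times V/N_\gamma$. Here $u$ acts by translation by $ru$. The induced norm at $(y,r)$ is the operator norm on $L^2(\Theta_y)$ if $r>0$. It is the supremum norm of the Fourier transform in $u$ if $r=0$. So it does not depend on $\gamma$.

Let $\Af$ be the completion for the supremum of these norms. It is a $C_0(Y\times[0,1])$-algebra. We write $\Af_r$ for its restriction to $Y\times\{r\}$. The Fourier transform gives $\Af_0=\Bf(\Tc\times_YV^*)$.
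\end{construction}

\begin{proposition}\label{prop:deform}
The maps $\Af\to\Af_0$ and $\Af\to\Af_1$ are $\KU$-equivalences.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:sheaf} we may fix $y$. By the extension property, $\Af_y$ is the completion of the algebra of all kernels on $\Tc_y$. It splits into blocks as in \ref{ssec:fibres}.

Extend each $\chi_j|_{N_2}$ to a character of $V_2$, and conjugate by the diagonal matrix of these extensions. Each block becomes a matrix algebra over the $C^*$-algebra of the groupoid
$$V_1\times\big(([0,1]\times T)\rtimes V_2\big)\times_{[0,1]}\mathbb TZ,$$
where $\mathbb TZ$ is the tangent groupoid of $Z$. A diffeomorphism $Z\simeq V_3$ identifies this groupoid with $([0,1]\times T\times V_3)\rtimes V_y$.

The kernel of either evaluation is thus a crossed product by $V_y$ of the functions on $J\times T\times V_3$, where $J$ is a half-open interval. It has trivial $K$-theory by Connes' Thom isomorphism \cite{Co1}.
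\end{proof}

The proof also shows that each block of $\Af_{1,y}$ is Morita equivalent to $C_0(V_1^*\times\check T)$.

\subsection{The Poincar\'e bimodule}

\begin{definition}\label{def:P}
A \emph{Poincar\'e section} of weight $(\chi,\check\chi)$ is a family of continuous functions $\Phi_\gamma(\theta,\xi)$ on $\Theta\times_Y\check\Theta$ over $Y_\gamma$, subject to two conditions. First,
\begin{equation}\label{eq:P}
\begin{aligned}
\Phi_\gamma(\theta+\nu+a,\xi)&=\chi(\nu)\,\ee\big(\la\xi,\nu\ra+\la\xi-\check\mu(\xi),a\ra\big)\,\Phi_\gamma(\theta,\xi)&&(\nu\in N_\gamma,\ a\in A_y),\\
\Phi_\gamma(\theta,\xi+\check\nu+\check a)&=\check\chi(\check\nu)^{-1}\,\ee\big(\la\check a,\mu(\theta)\ra\big)\,\Phi_\gamma(\theta,\xi)&&(\check\nu\in N_\gamma^*,\ \check a\in C_y).
\end{aligned}
\end{equation}
Second, the functions
$$\Phi^0_\gamma(w,s;\check w,\check s)=\ee(-\la\check w,s\ra)\,\Phi_\gamma(w+s,\check w+\check s)$$
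on $\Omega_y\times S_y\times\check\Omega_y\times\check S_y$ satisfy, with $p=p_{\sigma v}$,
\begin{equation}\label{eq:Ptrans}
\Phi^0_\sigma(w,ps;\check w,p^{-T}\check s)=\Phi^0_v(w,s;\check w,\check s).
\end{equation}
\end{definition}

\begin{lemma}\label{lem:P}
Formula \eqref{eq:Ptrans} is a bijection between the solutions of \eqref{eq:P} for $v$ and for $\sigma$. These bijections preserve continuity, and satisfy the cocycle condition.
\end{lemma}
\begin{proof}
We have $\mu(w+s)=s|_{C_y}$ and $\check\mu(\check w+\check s)=\check s|_{A_y}$. Substituting in \eqref{eq:P}, we find that a function is of the form $\Phi^0_\gamma$ if and only if it obeys the following rules.
\begin{itemize}
\item[(i)] Adding $\nu\in N_\gamma$ to $s$ multiplies it by $\chi(\nu)\,\ee(\la\check s,\nu\ra)$. Adding $\check\nu\in N_\gamma^*$ to $\check s$ multiplies it by $\check\chi(\check\nu)^{-1}$.
\item[(ii)] Suppose $s'-s\in C_y^\perp$ and $w'+s'\equiv w+s$ modulo $A_y$. Replacing $(w,s)$ by $(w',s')$ multiplies it by $\ee(\la\check w,w'-w\ra)$.
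\item[(iii)] Suppose $\check s'-\check s\in A_y^\perp$ and $\check w'+\check s'\equiv\check w+\check s$ modulo $C_y$. Replacing $(\check w,\check s)$ by $(\check w',\check s')$ multiplies it by $\ee(\la\check s'-\check s,s\ra)$.
\end{itemize}
The substitution $(s,\check s)\mapsto(ps,p^{-T}\check s)$ preserves the pairing, and carries (i) for $v$ to (i) for $\sigma$. It preserves (ii) and (iii) by \eqref{eq:n}.

Continuity is checked with $s$ and $\check s$ locally constant, as in Lemma \ref{lem:coords}. Around a closed chain of charts, $s$ changes by an element of $L_b$, and $\check s$ by an element of $\check L_{\check b}$. For such elements the multipliers in (i) are $1$.
\end{proof}

Over $Y_\gamma$, the rules for $\nu$ and $\check\nu$ describe the usual Poincar\'e bundle, tensored with flat line bundles. The rules for $a$ and $\check a$ describe invariance under fibrewise actions of compact tori over closed subsets of $Y$. By Lemma \ref{lem:P}, the quotients of the circle bundles by these actions glue. Poincar\'e sections therefore have the extension property.

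Let $\Ec$ be the space of matrices $(\Phi_{jk})$ of compactly supported Poincar\'e sections of weight $(\chi_j,\check\chi_k)$ over $U_j\cap\check U_k$. It is a right $\Bf(\check\Tc)$-module. Extending sections by zero, we put
$$\la\Phi,\Phi'\ra(\xi)=\int_{V/N_\gamma}\Phi(\theta,\xi)^*\,\Phi'(\theta,\xi)\,d\theta,\qquad[\Phi,\Phi'](\theta,u)=\int_{V^*/N_\gamma^*}\Phi(\theta,\xi)\,\Phi'(\theta+u,\xi)^*\,d\xi .$$

\begin{proposition}\label{prop:bimodule}
The completion of $\Ec$ is a full Hilbert module over $\Bf(\check\Tc)$. The form $[-,-]$ embeds its algebra of compact operators $\Kc(\Ec)$ in $\Af_1$, and this embedding is a $\KU$-equivalence.
\end{proposition}
\begin{proof}
Over $Y_\gamma$, the two formulas are the inner products of the standard Morita equivalence between $C_0(V/N_\gamma)\rtimes V$ and $C_0(V^*/N_\gamma^*)$, with matrix coefficients. This equivalence is given by Fourier series. In particular both forms are positive, they define the same norm, and $[\Phi,\Phi']\Phi''=\Phi\la\Phi',\Phi''\ra$.

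By \eqref{eq:P}, the first form is invariant under $C_y$, and the second under $A_y$. Translating $\xi$ by $\check a\in C_y$ multiplies the second integrand by $\ee(\la\check a,\mu(\theta)-\mu(\theta+u)\ra)$. So $[\Phi,\Phi']$ vanishes unless $\theta$ and $\theta+u$ lie in the same component of $\Theta_y$.

In both integrands we may therefore use the same $s$ for the two factors, and the terms $\ee(-\la\check w,s\ra)$ cancel. The transition maps preserve the measures, by \eqref{eq:n}. Hence both forms are independent of the chart. In particular $\la\Phi,\Phi'\ra\in\Bf(\check\Tc)$.

Now fix $y$, and components $\mu$ and $\check\mu$ of the two fibres. Compare the rules \eqref{eq:P} on $N_1=N_\gamma\cap A_y$ and on $N_3^*=N_\gamma^*\cap C_y$. They force $\Phi_{jk}$ to vanish on these components unless
$$\chi_j|_\Gamma=\ee(-\check\mu)\qquad\text{and}\qquad\check\chi_k|_{\check\Gamma}=\ee(-\mu).$$
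Thus $\Ec_y$ matches the blocks of $\Af_{1,y}$ bijectively with those of $\Bf(\check\Tc_y)$.

Within one block, we choose $s\in V_3$ and $\check s\in V_1^*$ representing $\mu$ and $\check\mu$, and write $\theta=w+s$ and $\xi=\check w+\check s$. The dependence of $\Phi_{jk}$ on $V_1$ is through the character $\check w|_{V_1}\in\check Z$. Its dependence on $V_3^*$ is prescribed by \eqref{eq:P}. What remains is an arbitrary compactly supported section, over $Z\times\check Z\times T\times\check T$, of the Poincar\'e bundle of $T\times\check T$ twisted by flat line bundles.

This is the bimodule which realises the Morita equivalence between our block and $C_0(V_1^*\times\check T)$, restricted to the open subset $\check Z\times\check T$. Hence $\Ec_y$ is full. Moreover, $\Kc(\Ec_y)$ is the ideal of $\Af_{1,y}$ which corresponds in every block to
$$\check Z\times\check T\subset V_1^*\times\check T .$$
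Since $\check Z$ is open and convex, this inclusion is a $\KU$-equivalence.

Each $[\Phi,\Phi']$ thus lies in $\Af_{1,y}$ for every $y$. Its fibrewise distance from a given element of $\Af_1$ is upper semicontinuous, as one sees in each chart. A partition of unity on $Y$ shows that it lies in $\Af_1$. Fullness and the $\KU$-equivalence now follow from the fibrewise statements, by the extension property and Lemma \ref{lem:sheaf}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:T}]
Propositions \ref{prop:deform} and \ref{prop:bimodule} give a Morita equivalence followed by three $\KU$-equivalences:
\begin{equation}\label{eq:chain}
\Bf(\check\Tc)\ \sim\ \Kc(\Ec)\longrightarrow\Af_1\longleftarrow\Af\longrightarrow\Af_0=\Bf(\Tc\times_YV^*).\qedhere
\end{equation}
\end{proof}

\section{Proofs of the main results}

Throughout this section, $\Xc$ and $\check\Xc$ are as in Situation \ref{sit:deg} for Legendre dual data.

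\subsection{The equivalence}

\begin{theorem}\label{thm:a}
There is an equivalence of $\KU$-modules $\Psi\colon\KU(\check X)\simeq\Sigma^{-n}\KU(X,\alpha)$.
\end{theorem}
\begin{proof}
Propositions \ref{prop:nearby}, \ref{prop:sharp} and \ref{prop:cut}, together with their mirrors, give
$$\Sigma^{-|\Ed|}\KU(\check X)\simeq\KU_c(\check\Tc),\qquad\KU_c(\Tc\times_YV^*)\simeq\Sigma^{-|\Ed|}\KU_c(X\times_BV^*).$$
We join these by Theorem \ref{thm:T}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:3}]
The varieties are smooth by \cite[Proposition 2.2]{GS2}. Since $H^3(B,\Zb)$ is torsion-free, $\alpha=0$. This proves the first assertion.

The Atiyah--Hirzebruch spectral sequence of a closed oriented $6$-manifold degenerates (see \cite[Section 2]{Tr}). The index splits off $H^6$ from $\KU^0(X)$. Every torsion class in $H^2$ lifts to a torsion class $[\mathcal L]-1$. Hence $\Tors\KU^0(X)$ is an extension of $\Tors H^2$ by $\Tors H^4$.

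Poincar\'e duality and universal coefficients give $\Tors H^4\simeq\Tors H^3$ and $\Tors\KU^1\simeq\Tors\KU^0$. So both products in the corollary equal $|\Tors\KU^0(X)|$.
\end{proof}

\subsection{Monodromy}

\begin{theorem}\label{thm:b}
On $K$-groups, $\Psi$ carries the tensor product with $\Oc(1)$ to the monodromy along a generator of $\pi_1(\mathbb D\setminus0)$.
\end{theorem}
\begin{proof}
Where $\check b$ lies in the open star of $\check\sigma$, consider translation by $\check b-\check\sigma\in\Lambda_\eta^\perp\otimes\Rb$. It preserves the $f_i$, the set $\Theta$ and the function $\mu$. On overlaps, two such translations differ by the lattice vector $\check\sigma'-\check\sigma$. They therefore define automorphisms $\mathsf t$ of $X^\sharp$ and of $\Tc$, which commute with $c$.

Under the identifications $X^1\simeq\Xc^{\log}_{0,0}\simeq X^0$ we have $\pi_1=\pi_0\circ\mathsf t$. By Propositions \ref{prop:nearby} and \ref{prop:sharp}, the monodromy corresponds to $\mathsf t^*$.

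For each $j$ choose a maximal cell $\sigma_j\ni b_j$. On matrices, $\mathsf t^*$ is the above translation of $\theta$, followed by conjugation with the diagonal matrix $D_\sigma=(\chi_j(\check\sigma-\check\sigma_j))_j$. This is independent of $\sigma$. The same formula defines an automorphism of $\Af$ which commutes with the evaluations.

On $\Ec$, let $\mathsf t_\sigma$ be the translation followed by left multiplication with $D_\sigma$. It respects Definition \ref{def:P}, and it implements $\mathsf t^*$ on $\Kc(\Ec)$. By \eqref{eq:P},
$$\mathsf t_{\sigma'}=\ee\big(\la\xi,\check\sigma-\check\sigma'\ra\big)\,\mathsf t_\sigma .$$
These multipliers are the unitary transition functions of $\Oc(1)$ on $\check\Xc_0$, with respect to the monomial sections $z^{\check\sigma}$. They descend to $\check\Tc$, and are preserved by the mirrors of $\pi_0$ and $c$.

So twisting $\Ec$ by $\mathsf t^*$ on the left is the same as tensoring it with $\Oc(1)^{\pm1}$ on the right. The sign is fixed by orienting the loop. The theorem follows from \eqref{eq:chain}.
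\end{proof}

\subsection{The structure sheaf}

At $\theta=0$ all $f_i$ are positive. So the zero section of $V$ defines a section $B\to X^0$ which avoids the orbifold locus. This is the \emph{positive real section}.

\begin{theorem}\label{thm:c}
The class $\Psi(\Oc_{\check X})$ is a Thom class of the positive real section. That is, it comes from $\KU_c^0(\mathcal N\times_BV^*)$ for arbitrarily small neighbourhoods $\mathcal N$ of the section, and it restricts to a generator on a transverse disc over an interior point of each maximal cell.
\end{theorem}
\begin{proof}
Put $Y^+=\Bb\times\Rb^\Ed_{>0}$, and let $\beta$ be the generator of $\KU_c^*(\Rb^\Ed_{>0})$. All $g_i$ are positive on $Y^+$. So $\check\Tc$ is proper over $Y^+$, and $\Oc_{\check X}$ corresponds to the pullback of $\beta$. Nothing is collapsed in $\Tc$ over $Y^+$, so a small disc bundle $D\subset V|_{Y^+}$ is an open subset of $\Tc$.

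We work in the matrix entries of the trivial characters. The kernels with $\theta$ and $\theta+ru$ in $D$ embed the $C^*$-algebra of the fibrewise tangent groupoid of $D$ in $\Af$.

Let $\phi$ be a continuous function on $D$, with fibrewise compact support and fibrewise $L^2$-norm one. The formula $\Phi(\theta+\nu,\xi)=\ee(\la\xi,\nu\ra)\,\phi(\theta)$, for $\theta\in D$ and $\nu\in N_\gamma$, defines a Poincar\'e section over $Y^+$. It satisfies $\la\Phi,\Phi\ra=1$, and $[\Phi,\Phi]$ is the rank one projection onto $\phi$.

The image of $\Oc_{\check X}$ in the $K$-theory of $\Af_1$ is thus $\beta$ times a rank one projection on $L^2(D)$. The tangent groupoid computes the analytic index \cite[II.5]{Co2}, and the Bott element has index one. So the corresponding class for $\Af_0$ is $\beta$ times the Thom class of $D\times_{Y^+}V^*\simeq V\otimes\Cb$.

Near the zero section, $c$ is a homeomorphism, and $\pi_0$ is the base change of $\Bb\to B$. The latter map is proper with contractible fibres, and is a homeomorphism over the interiors of the maximal cells. The assertion follows.
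\end{proof}

\end{document}
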